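\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Assertion}[Theorem]{Assertion}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\OB}{\operatorname{OB}}
\newcommand{\inv}{^{-1}}

\begin{document}

\title[On Hopf plumbings of Milnor open books]{On Hopf plumbings of Milnor open books}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Milnor fibration of a plane curve singularity has long been known to be an iterated plumbing of positive Hopf bands. In this paper, we prove this for isolated hypersurface singularities of every dimension and in the symplectic category: the Milnor open book is obtained from the trivial open book by exactly $\mu$ positive Hopf plumbings (Corollary \ref{hypersurface}). For the links in $S^5$, even the smooth statement appears to be new. More generally, on an arbitrary isolated singularity, every Milnor open book is obtained by positive Hopf plumbings from that of a generic hyperplane section (Theorem \ref{main2}). We also show that any finite number of them have a common stabilization which is again a Milnor open book (Theorem \ref{common}).
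\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $(X,0)\subset(\C^N,0)$ be a reduced analytic germ of pure dimension $n+1\ge2$ which is smooth outside of the origin, and let $f:(X,0)\to(\C,0)$ be a holomorphic function without critical points on $X\setminus\{0\}$. The Milnor fiber $F_f$ is a Liouville domain and the monodromy $h_f$ is a symplectomorphism of $F_f$. The pair $\OB(f)=(F_f,h_f)$ is called {\em the Milnor open book} of $f$ (\cite{Milnor,Giroux,CNP}). For a Morse function on $\C^{n+1}$, the page is the disc cotangent bundle of $S^n$ and the monodromy is the Dehn twist. This is {\em the positive Hopf band}.

In their study of sums of open books in higher dimensions, Ozbagci and Popescu-Pampu \cite{OP} asked which Milnor open books are indecomposable, and when a Milnor open book is a sum of other ones. For $X=\C^{n+1}$, the following is known. If $n=1$, $\OB(f)$ is an iterated plumbing of Hopf bands (Stallings \cite{Stallings}, Ishikawa \cite{Ishikawa}). If $n\ge3$, the same is true for the underlying smooth open book, since it is classified by the Seifert matrix and this matrix can be taken triangular (Durfee \cite{Durfee}). This argument says nothing about the symplectic structure, and it breaks down for $n=2$, where the Seifert matrix does not determine the knot (Saeki \cite{Saeki}). The symplectic statement is known for suspensions $f(\mathbf x)+y^2$; see for example \cite[Proposition 6.2]{Yildirim}. The Giroux correspondence (\cite{Giroux,BHH}) compares two open books only after both of them have been stabilized.

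For the page alone, more is known. L\^e and Perron \cite{LP} showed that $F_f$ is a smooth 4-ball with $\mu$ 2-handles when $X=\C^3$. For a singular $X$, Siersma \cite{Siersma} and Tib\u ar \cite{Tibar} proved that $F_f$ has the homotopy type of a bouquet of $F_\ell$ and some $n$-spheres, where $\ell$ is a generic linear form.

Our aim is to prove such a decomposition for the page and the monodromy together. We show in \S\ref{pairs} and \S\ref{proof} that $\OB(f)$ is obtained from $\OB(\ell)$ by positive Hopf plumbings, for every $X$ and $f$ (Theorem \ref{main2}). No deplumbing is used. For a smooth $X$, this settles the decomposition problem: every Milnor open book is a sum of $\mu$ copies of the one of a Morse function (Corollary \ref{hypersurface}). For a singular $X$, it reduces the problem to the single open book $\OB(\ell)$, whose decomposability we do not decide.

As in \cite{LP,Siersma,Tibar} and in the work of Gabrielov \cite{Gabrielov}, we use the discriminant curve of the mapping $(\ell,f)$. We also use the idea that a Markov move of a branch locus lifts to a Hopf plumbing, which appears for 3-manifolds in Montesinos--Morton \cite{MM}. The new ingredient is an explicit two-parameter family of discs (\S\ref{refolding}) which performs all these moves at once.

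\section{Preliminary}
\subsection{Open books}
By {\em an open book} we mean a pair $(F,h)$, where $F$ is a Liouville domain of dimension $2n$ and $h$ is an exact symplectomorphism which is the identity near $\partial F$. We identify two pairs if they are related by isomorphisms and deformations. By Moser's argument, an open book is the same as a smooth family of Liouville domains over $S^1$, trivialized near the boundary, up to deformation.

\subsection{Hopf plumbing}
Let $L\subset F$ be a properly embedded Lagrangian disc with Legendrian boundary. Attach a Weinstein $n$-handle $H$ along $\partial L$. Then $L$ and the core of $H$ form a Lagrangian sphere $S$. Let $\tau_S$ be the right-handed Dehn twist along $S$. We say that $(F\cup H,\,h\circ\tau_S)$ is obtained from $(F,h)$ by {\em a positive Hopf plumbing}. This operation is also called a stabilization (\cite{Giroux,vanKoert}). If the discs $L_1,\dots,L_\nu\subset F$ have disjoint boundaries, then
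\begin{equation}\label{plumbing}
(F\cup H_1\cup\dots\cup H_\nu,\ h\circ\tau_{S_\nu}\circ\dots\circ\tau_{S_1})
\end{equation}
is obtained by $\nu$ successive plumbings. The interiors of the discs may intersect.

\subsection{Milnor open book}
Let $\la$ be the standard Liouville form of $\C^N$ and let $B_\eps$ be the closed ball of radius $\eps$. For $0<\eta\ll\eps\ll1$, the fibers
\[
X\cap B_\eps\cap f\inv(\eta e^{it}),\qquad t\in\mathbb R/2\pi\mathbb Z,
\]
are Liouville domains. Near the boundary this family extends over the disc $|f|\le\eta$, and this gives its trivialization there. The resulting open book is $\OB(f)$.

\subsection{Lefschetz fibrations}
Let $\DD\subset\C$ be a disc with the standard Liouville form $\la_\DD$. {\em An exact Lefschetz fibration} is a mapping $\pi:E\to\DD$ of a compact $2n$-manifold with corners, together with a 1-form $\la_E$, with the following properties. The regular fibers are Liouville domains, and $(E,\la_E)$ is a product near the union of the boundaries of the fibers. There are finitely many critical points, with distinct critical values in the interior of $\DD$. Near each of them, $\pi$ is a holomorphic Morse function and $d\la_E$ is K\"ahler. For $n=1$, this is a simple branched covering. We use the following standard facts.

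\begin{Lemma}[{\cite[\S\S15--16]{Seidel}, \cite{GP}}]\label{Lefschetz}
{\rm(1)} For $K\gg0$, the form $\la_E+K\pi^*\la_\DD$ makes $E$ a Liouville domain after the corners are rounded. The result is unique up to deformation, and the same holds for compact families.

{\rm(2)} Let $\DD_0\subset\DD$ be a smaller disc, and join the critical values outside of $\DD_0$ to $\partial\DD_0$ by disjoint arcs. Then up to deformation, $E$ is obtained from $\pi\inv(\DD_0)$ by attaching Weinstein $n$-handles along the vanishing cycles. Their cores are the thimbles over the arcs.

{\rm(3)} Consider a family of fibrations depending on a small parameter $c\in\C$. Suppose that over a small disc with coordinate $\zeta$ it is the pull-back, by $\zeta\mapsto\zeta^2+c$, of a fixed Lefschetz fibration with critical value $0$, and that elsewhere it is Lefschetz also for $c=0$. Then the monodromy of the total spaces along a positive circle around $c=0$ is $\tau_S$. Here $S$ is the union of the two thimbles over the halves of the segment joining $\pm\sqrt{-c}$.
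\end{Lemma}

Assertion (3) is the symplectic Picard--Lefschetz theorem for the Morse function $c=\pi-\zeta^2$.

\section{Ordered pairs of functions}\label{pairs}
\subsection{The discriminant curve}
Let $g,f:(X,0)\to(\C,0)$ be functions without critical points on $X\setminus\{0\}$. Put
\[
\Phi=(g,f):(X,0)\to(\C^2,0)
\]
and let $(z,w)$ be the coordinates of $\C^2$. Let $\Ga$ be the closure of the critical set of $\Phi$ on $X\setminus\{0\}$ and put $\De=\Phi(\Ga)$. Our first condition is:

\smallskip\noindent
(A1) {\em $\Phi$ is a submersion at every point of $\Phi\inv(0)\setminus\{0\}$.}

\smallskip
Under (A1), $\Phi|_\Ga$ is finite. By Sard's theorem, $\Ga$ and $\De$ are curves, possibly empty. Along a branch of $\Ga$, the forms $df$ and $dg$ are non-zero multiples of each other on $TX$. If one of $f,g$ vanished on this branch, so would the other, which contradicts (A1). Thus the branches of $\De$ have Puiseux expansions
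\begin{equation}\label{Puiseux}
w=c_jz^{\alpha_j}+\text{(higher terms)},\qquad c_j\ne0,\ \alpha_j>0.
\end{equation}
We call $(g,f)$ {\em an ordered pair} if it satisfies (A1) and the next two conditions.

\smallskip\noindent
(A2) {\em Over each point $(z,w)\in\De\setminus\{0\}$ there is exactly one point of $\Ga$, and it is a non-degenerate critical point of $f|_{g=z}$.}

\smallskip\noindent
(A3) {\em $f/g$ is bounded on $\Ga\setminus\{0\}$, that is, $\alpha_j\ge1$ for every $j$.}

\smallskip
Condition (A2) is symmetric in $f$ and $g$: at a point where $df=c\,dg$, it concerns the Hessian of $f-cg$ on $\ker d\Phi$. Using intersection numbers at the origin, we put
\[
\nu(g,f)=\De\cdot\{w=0\}-\De\cdot\{z=0\}.
\]

\subsection{Generic hyperplane sections}
A linear form $\ell$ on $\C^N$ is {\em generic for $X$} if it is not a limit of covectors conormal to $X$ at points of $X\setminus\{0\}$ tending to $0$. These limits form a proper algebraic cone, so the generic forms make a connected open set. By Whitney's condition (b), the spaces $X\cap\ell\inv(0)$ have a common Milnor radius when $\ell$ moves in a compact subset of it. Therefore $\OB(\ell)$ does not depend on the generic form $\ell$.

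\begin{Lemma}\label{Sard}
Let $M\subset\C^N$ be a complex submanifold. For almost every linear form $\ell$, the function $\ell|_M$ has non-degenerate critical points with distinct critical values.
\end{Lemma}
\begin{proof}
Non-degeneracy means that $\ell$ is a regular value of the projection of the conormal bundle of $M$ to $(\C^N)^*$, and we apply Sard's theorem. A non-degenerate critical point $p(\ell)$ depends holomorphically on $\ell$, and the differential of $\ell\mapsto\ell(p(\ell))$ is $p(\ell)$. Hence the critical values of distinct points agree only on a countable union of hypersurfaces.
\end{proof}

\begin{Lemma}\label{generic}
For almost every linear form $\ell$, the pair $(\ell,f)$ is ordered.
\end{Lemma}
\begin{proof}
Take $\ell$ generic for $X$ and for $f\inv(0)$. Then $\ell$ has no critical points on $X\setminus\{0\}$ and (A1) holds. By Lemma \ref{Sard}, we may assume that (A2) holds over the lines $w=1/k$ for all large integers $k$. The set where (A2) fails is a union of punctured branches of $\De$, and every branch meets these lines. So this set is empty.

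On a branch of $\Ga$, write $d\ell=c\,df$ on $TX$. Restricting to the branch, we get $c=dz/dw$. If $\alpha_j<1$, then $c\to0$ at the origin. Let $\tilde f$ be an extension of $f$ to $(\C^N,0)$. The covectors $\ell-c\,d\tilde f$ are conormal to $X$ and they tend to $\ell$, which is a contradiction. This proves (A3).
\end{proof}

\subsection{Main theorem}
\begin{Theorem}\label{main1}
Let $(g,f)$ be an ordered pair. Then $\OB(f)$ is obtained from $\OB(g)$ by $\nu(g,f)$ positive Hopf plumbings. More precisely, it has the form \eqref{plumbing} with $(F,h)=(F_g,h_g)$.
\end{Theorem}

Together with Lemma \ref{generic} and a count of Euler characteristics, this gives:

\begin{Theorem}\label{main2}
Let $f:(X,0)\to(\C,0)$ be any function without critical points on $X\setminus\{0\}$ and let $\ell$ be a generic linear form. Then $\OB(f)$ is obtained from $\OB(\ell)$ by
\[
(-1)^n\bigl(\chi(F_f)-\chi(F_\ell)\bigr)
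\]
positive Hopf plumbings along discs in $F_\ell$.
\end{Theorem}

\section{Proof of Theorem \ref{main1}}\label{proof}
\subsection{Outline of the argument}
Both open books are pulled back by $\Phi$ from loops of discs in $\C^2$, horizontal for $f$ and vertical for $g$. We push these discs to a 3-sphere and join the two loops by a family of discs parametrized by an annulus. Exactly $\nu$ members of this family are tangent to $\De$, and each of them contributes one plumbing.

\subsection{A good representative}
Choose $\eps$ small, and then a small bidisc $D\times D'=\{|z|\le\de,\ |w|\le\de'\}$. Put
\[
\mathcal N=X\cap B_\eps\cap\Phi\inv(D\times D').
\]
By (A1), $\Phi:\mathcal N\to D\times D'$ is a trivial fibration near $\partial B_\eps$. Fix a trivialization there. Using a cut-off function, we replace $\la$ near $\partial B_\eps$ by the pull-back of its restriction to the central fiber, and we call the result $\la'$. If the bidisc is small, all forms on the segment from $\la$ to $\la'$ are Liouville forms on the regular fibers. We fix $\la'$ and allow ourselves to shrink the bidisc further, with $\de\ll\de'$. Then $\De$ misses $D\times\partial D'$. Moreover $\De\setminus\{0\}$ is smooth, disjoint from the axes, and transverse to the horizontal and vertical lines.

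\subsection{Test discs}
{\em A test disc} is a continuous mapping
\[
\si:\DD\to(D\times D')\setminus\{0\}
\]
such that $\si\inv(\De)$ is a finite set of interior points, each with local intersection number $+1$. It need not be an embedding. In a continuous family of test discs, the number of these points is a constant linking number, and so they move continuously. We will use the following remark several times. Let $u$ be a local equation of $\De$. Suppose that a neighborhood of $p\in\si\inv(\De)$ consists of two half-discs, and that $u\circ\si$ is an orientation-preserving smooth embedding on each of them. Then the intersection number at $p$ is $+1$.

A test disc is {\em normal} if it is smooth and has the form
\[
\si(\zeta)=(z_p,\ w_p+b_p(\zeta-p)),\qquad b_p\ne0,
\]
near each $p\in\si\inv(\De)$. By (A2), the pull-back $E_\si\to\DD$ of $(\mathcal N,\la')$ by a normal test disc is an exact Lefschetz fibration with critical values $\si\inv(\De)$.

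\begin{Lemma}\label{normal}
A compact family of test discs can be deformed to a family of normal ones. The result is unique up to a deformation through normal test discs.
\end{Lemma}
\begin{proof}
Near $\si(p)$, write $\De$ as a graph $w=w(z)$ and take coordinates $(z,u)$ with $u=w-w(z)$. We make $z\circ\si$ constant near $p$ by a linear homotopy. Since the intersection number is $1$, we have $u\circ\si=(\zeta-p)e^{\gamma}$ with $\gamma$ continuous on a punctured neighborhood of $p$. Deform $\gamma$ linearly near $p$ to a constant, for example to its mean value over a small circle. This homotopy is continuous at $p$ and creates no new zeros. Finally we approximate by a smooth mapping away from $\si\inv(\De)$. All steps work with parameters, and normal test discs can be kept normal. Applying them to a homotopy, we get the uniqueness.
\end{proof}

By {\em a loop} we mean a family of test discs $\si_t$, $t\in\mathbb R/2\pi\mathbb Z$, whose restriction to $\partial\DD$ does not depend on $t$. After adding a collar, we may assume that this holds near $\partial\DD$. By Lemmas \ref{Lefschetz} and \ref{normal}, {\em a loop determines an open book}. Homotopic loops give the same open book, and the concatenation of loops corresponds to the composition of monodromies.

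Let $a\subset\DD$ be an arc which meets $\si\inv(\De)$ exactly in its two ends. We say $a$ is {\em folded} if $\si|_a$ runs along a path and then returns along the same path. A given folded arc, or a family of them, can be kept folded in Lemma \ref{normal}. To do this, first make the path a straight vertical segment near its end on $\De$, and then use the value of $\gamma$ on the arc as the constant. The parallel transport of $E_\si$ is pulled back from $\mathcal N$. Thus the thimbles over the two halves of $a$ have the same boundary, and they form a Lagrangian sphere $S(a)$. It varies continuously with $(\si,a)$.

\subsection{The loops of $f$ and $g$}
On the 3-sphere $\partial(D\times D')$, we use the coordinates
\[
\theta=\arg z,\qquad\vphi=\arg w,\qquad r=\frac{|w|/\de'}{|z|/\de+|w|/\de'}\in[0,1].
\]
The angle $\vphi$ is collapsed at $r=0$, and $\theta$ is collapsed at $r=1$. Consider the discs
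\[
P_t=\{\vphi=t\},\qquad Q_t=\{\theta=t\}.
\]
Their boundaries are the circles $r=0$ and $r=1$, oriented by $\theta$ and $\vphi$ respectively.

The link $\La=\De\cap\partial(D\times D')$ is contained in $0<r<1/2$, and $\theta$ is a local parameter on it. Write $\vphi'=d\vphi/d\theta$ along $\La$. As $\de\to0$, we have $\vphi'\to\alpha_j$ on the $j$-th branch by \eqref{Puiseux}, and also $\vphi-\theta\to\arg c_j$ if $\alpha_j=1$. Multiplying $f$ by a constant of modulus one, we may assume that $c_j$ is not a positive real number whenever $\alpha_j=1$. By (A3), there is $0<\kappa<1/2$ such that for every small $\de$,
\begin{equation}\label{slope}
\begin{cases}
\vphi'>1-\kappa&\text{on }\La,\\
\vphi'>1&\text{at the points of $\La$ where }\vphi-\theta\in[-2\pi\kappa,2\pi\kappa]\bmod2\pi.
\end{cases}
\end{equation}

Consider a surface of the form (curve in the $(\theta,\vphi)$-torus)$\,\times\,$(interval of $r$). Orient it by $(-\partial_r,v)$, where $v=(v_1,v_2)$ is the tangent vector of the curve. Then its intersection with $\La$ at a point is transverse and positive if
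\begin{equation}\label{sign}
v_1\vphi'-v_2>0.
\end{equation}
Indeed the intersection is governed by this determinant, and the sign is fixed by the complex line $z=\text{const}$, for which $v=(0,-1)$. For $P_t$ we have $v=(1,0)$. So $\{P_t\}$ and $\{Q_t\}$ are loops of test discs.

\begin{Lemma}\label{two-loops}
The open books of the loops $\{P_t\}$ and $\{Q_t\}$ are $\OB(f)$ and $\OB(g)$.
\end{Lemma}
\begin{proof}
For $0<\eta\le\de'$, the discs
\[
\bigl(D\times\{\eta e^{it}\}\bigr)\cup\bigl(\partial D\times[0,\eta]e^{it}\bigr)
\]
are test discs, and $\eta=\de'$ gives $P_t$. Thus we may take $\eta$ arbitrarily small. Then the annular part misses $\De$ and only serves to trivialize the boundary. It remains to compare the domains $\mathcal N\cap f\inv(\eta e^{it})$, with the form $\la'+Kg^*\la_\DD$, with the Milnor fibers.

Near the boundary of these domains, the Liouville field converges as $K\to\infty$ to the sum of the Liouville field of the fibers of $\Phi$ and the horizontal lift of the radial field of $D$. The convergence is uniform in small $\eta$. The limit points outward on $|g|=\de$. It also points outward on $\partial B_\eps$, because there the second summand is $O(\de)$. The same holds for the forms between $\la'$ and $\la$. So we may use $\la+Kg^*\la_\DD$, with $K$ independent of $\eta$. Its Liouville field is a gradient of $\psi_K$, where
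\[
\psi_k=\|\mathbf x\|^2+k|g|^2.
\]
Put $V=X\cap f\inv(0)$. For small $\eps$, the gradients of $\|\mathbf x\|^2$ and $|g|^2$ never point in opposite directions on $V\cap B_\eps\setminus\{0\}$, by the curve selection lemma (\cite[\S3]{Milnor}). Hence no $\psi_k$, $k\ge0$, has a critical point there. For a small $c>0$, the part $\psi_K\ge c$ of $\mathcal N\cap V$ is therefore a Liouville collar. So is the corresponding part of $\mathcal N\cap f\inv(w)$ for $|w|\le\eta$, if $\eta$ is small. Remove this collar, deform $k$ from $K$ to $0$ in the domains $\{f=w,\ \psi_k\le c\}$, and finally increase $c$ to $\eps^2$. We arrive at the family defining $\OB(f)$. The proof for $g$ is the same.
\end{proof}

\subsection{Refolding}\label{refolding}
Consider the annulus
\[
C=\{\theta=\vphi\}=\{(t,t,r)\mid t\in\mathbb R/2\pi\mathbb Z,\ 0\le r\le1\},
\]
oriented with $v=(1,1)$. By \eqref{slope} and \eqref{sign}, it meets $\La$ transversely and positively. The number of intersection points is the degree of $\vphi-\theta$ on $\La$, which is $\nu=\nu(g,f)$. Denote them by
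\[
p_i=(t_i,t_i,r_i),\qquad i=1,\dots,\nu.
\]
We may assume that the $t_i$ are distinct. To achieve this, replace $\theta,\vphi$ by $\theta+\beta r,\ \vphi+\beta r$ with a small generic $\beta$. This preserves $C$ and \eqref{slope}, and changes the loops $\{P_t\},\{Q_t\}$ by a homotopy. Shifting the origin of both angles, we assume that $0<t_1<\dots<t_\nu<2\pi$.

Let $\DD$ be the disc of radius $2$ with polar coordinates $(\rho,\omega)$. Define
\[
\si_t(\rho,\omega)=
\begin{cases}
(t,\ \omega,\ \rho),&0\le\rho\le1,\\
(\omega,\ \omega,\ 2-\rho),&1\le\rho\le2.
\end{cases}
\]
This is continuous because $\theta$ is collapsed at $r=1$. It maps the inner disc $\DD_0=\{\rho\le1\}$ onto $Q_t$ and the outer annulus onto $C$, preserving the orientations. Observe that it folds the radius $\omega=t$ in half:
\begin{equation}\label{fold}
\si_t(\rho,t)=\si_t(2-\rho,t).
\end{equation}

Take $0<s\le1$ and cut $\DD$ along the segment $s\le\rho\le2-s$ of this radius. The slit has two lips. Close it in the other way, by gluing {\em each lip to itself} with $\rho\sim2-\rho$. The two ends of the slit become one point, which we call {\em the vertex}. The result is again a disc, and by \eqref{fold} the mapping $\si_t$ descends to it. For $t=0$, identify the new disc with $\DD$, continuously in $s$, by homeomorphisms which are the identity outside of a small neighborhood of the slit. For other $t$, conjugate these identifications by the rotation of angle $t$. In this way we get a continuous family
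\[
\si_{t,s}:\DD\to\partial(D\times D'),\qquad(t,s)\in\mathbb R/2\pi\mathbb Z\times(0,1],
\]
with a fixed boundary and with $\si_{t,1}=\si_t$.

A point of $\si_{t,s}\inv(\La)$ other than the vertex has a neighborhood which is a piece of $Q_t$, a piece of $C$, or the union of a half-disc of $Q_t$ and a half-disc of $C$. Its intersection number is therefore $+1$. The vertex is mapped to $(t,t,s)$. Thus {\em $\si_{t,s}$ is a test disc except for the $\nu$ parameters $(t_i,r_i)$.} We now examine three kinds of parameters.

\subsection{Case 1}{\em $s=1$.}
Over the outer annulus the family does not depend on $t$, and over $\DD_0$ it is the loop $\{Q_t\}$. The critical values in the outer annulus are the points $(\rho,\omega)=(2-r_i,t_i)$. Join them to $\partial\DD_0$ by radial segments. These are disjoint because the $t_i$ are distinct. From Lemma \ref{Lefschetz}\,(2) and Lemma \ref{two-loops} we get:

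\begin{Assertion}\label{top}
The open book of the loop $\{\si_{t,1}\}$ is $(F_g\cup H_1\cup\dots\cup H_\nu,\,h_g)$. Here $h_g$ is extended by the identity, and the core of $H_i$ is the thimble over the $i$-th radial segment.
\end{Assertion}

\subsection{Case 2}{\em $s$ is small.}
Fix $0<s_0<r_-<r_+<1$ so that $r_-<r<r_+$ on $\La$.

\begin{Assertion}\label{bottom}
The loop $\{\si_{t,s_0}\}$ is homotopic to $\{P_t\}$.
\end{Assertion}
\begin{proof}
Each of the two loops is obtained from its member $t=0$ by conjugation, using the rotation $(\theta,\vphi)\mapsto(\theta+t,\vphi+t)$ of the sphere and the rotation of $\DD$ by $t$. So it suffices to deform $\si_{0,s_0}$ to $P_0$, relative to the boundary, through mappings whose rotated copies are all test discs.

For $0\le b\le1$, let $\gamma_b$ be the closed curve in the $(\theta,\vphi)$-torus which goes straight from $(0,0)$ to $(2\pi,2\pi b)$ and then straight down to $(2\pi,0)$. In the refolded disc, a level $s_0<r<1$ consists of the two circles $\rho=2-r$ and $\rho=r$, cut at $\omega=0$ and joined into one circle. Its image is $\gamma_1\times\{r\}$. Hence $\si_{0,s_0}$ consists of three concentric parts:
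\begin{itemize}
\item a disc mapped into the solid torus $r\ge r_+$;
\item the product $\gamma_1\times[r_-,r_+]$;
\item an annulus mapped into the solid torus $r\le r_-$.
\end{itemize}
The disc $P_0$ has the same description with $\gamma_0$ in place of $\gamma_1$.

Deform the middle part through $\gamma_b\times[r_-,r_+]$, and extend this homotopy to the other two parts inside their solid tori. These solid tori are invariant under the rotations and miss $\La$. The vertical side of $\gamma_b$ satisfies \eqref{sign}. For the sloped side, \eqref{sign} reads $\vphi'>b$. This follows from the first line of \eqref{slope} if $b\le1-\kappa$. If $b\ge1-\kappa$, then $\vphi-\theta\in[-2\pi\kappa,0]$ on this side and on all its rotated copies, and we use the second line. Thus all the rotated mappings are test discs.

At $b=0$ we have a mapping which agrees with $P_0$ on the middle part. A solid torus is homotopy equivalent to a circle. Hence the two mappings of the central disc are homotopic relative to the boundary. The same holds for the outer annulus, after composing with a suitable power of the Dehn twist of this annulus. This twist is isotopic to the identity of $\DD$ relative to $\partial\DD$, so the assertion follows.
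\end{proof}

\subsection{Case 3}{\em $(t,s)$ is near $(t_i,r_i)$.}
Identify the parameter $(t,s)$ with the point $(t,t,s)\in C$, and give the parameter annulus the orientation $(-\partial_s,\partial_t)$ of $C$. Let $\xi_i$ be the closed path which starts at $(t_i,1)$, descends along $t=t_i$, turns once positively around $(t_i,r_i)$, and returns. Let $a_i\subset\DD$ be the segment
\[
\omega=t_i,\qquad r_i\le\rho\le2-r_i.
\]
It is a folded arc for $\si_{t_i,1}$, as $p_i$ is the only point of $\La\cap C$ with $\theta=t_i$.

\begin{Assertion}\label{twist}
The monodromy along $\xi_i$ is the right-handed Dehn twist along $S(a_i)$.
\end{Assertion}
\begin{proof}
Take coordinates $(z,u)$ at $p_i$ as in Lemma \ref{normal}. A neighborhood of the vertex consists of a small disc in $Q_t$ and a small disc in $C$, both centered at $(t,t,s)$. They are slit along the same arc $\{(t,t,r)\mid r\ge s\}$. Look from the vertex along this arc. The lip on the side $\omega>t$ is the left one in $Q_t$ and the right one in $C$, so the two discs are glued crosswise. The function $u$ embeds each of them in $\C$, preserving the orientation. Therefore $u\circ\si_{t,s}$ is a double covering branched at the vertex. In a topological coordinate $\zeta$ depending continuously on $(t,s)$, we have
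\[
u\circ\si_{t,s}=\zeta^2+c,\qquad c=u(t,t,s).
\]
Since $C$ meets $\La$ positively, $c$ is a positively oriented coordinate of the parameter annulus at $(t_i,r_i)$.

We reparametrize $\DD$ so that $\zeta$ becomes a fixed linear coordinate, and we make $z\circ\si_{t,s}$ constant near the vertex by a linear homotopy. Away from the vertex, the intersections with $\De$ remain simple also for $c=0$. By Lemma \ref{Lefschetz}\,(3), the monodromy along a small circle is the Dehn twist along the sphere over the segment joining $\pm\sqrt{-c}$.

For $t=t_i$ and $r_i<s\le1$, consider the two segments $r_i\le\rho\le s$ and $2-s\le\rho\le2-r_i$ of the radius $\omega=t_i$. They meet at the vertex and form a folded arc for $\si_{t_i,s}$. For $s$ close to $r_i$, this arc is the preimage under $\zeta^2+c$ of a short embedded arc from $c$ to $0$. Straightening the latter, we deform it through folded arcs to the segment joining $\pm\sqrt{-c}$. For $s=1$ it is $a_i$. Thus the sphere is carried to $S(a_i)$ along $t=t_i$.
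\end{proof}

\subsection{End of the proof}
The sphere $S(a_i)$ is the union of the core of $H_i$ and of the thimble over $a_i\cap\DD_0$. The latter is a Lagrangian disc in the part over $\DD_0$. Transport this sphere from $t=t_i$ back to $t=0$ along $s=1$. The transport is supported over $\DD_0$, so we obtain a sphere
\[
S_i=L_i\cup(\text{core of }H_i),
\]
where $L_i\subset F_g$ is a Lagrangian disc bounded by the attaching sphere of $H_i$.

In the oriented annulus $s_0\le s\le1$, the circle $s=s_0$ is the outer boundary, and it is positively oriented by $t$. In the complement of the points $(t_i,r_i)$, it is homotopic to the circle $s=1$ with $\xi_1,\dots,\xi_\nu$ inserted at the times $t_1,\dots,t_\nu$. By Assertions \ref{top} and \ref{twist}, its open book is
\[
(F_g\cup H_1\cup\dots\cup H_\nu,\ h_g\circ\tau_{S_\nu}\circ\dots\circ\tau_{S_1}).
\]
By Assertion \ref{bottom} and Lemma \ref{two-loops}, it is also $\OB(f)$. This proves Theorem \ref{main1}.\qed

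\section{Geometric structure of Milnor open books}
\subsection{Hypersurfaces}
For $X=\C^{n+1}$, the open book $\OB(\ell)$ is trivial: the page is the standard ball and the monodromy is the identity. As $\chi(F_f)=1+(-1)^n\mu$, Theorem \ref{main2} gives the following.

\begin{Corollary}\label{hypersurface}
Let $f:(\C^{n+1},0)\to(\C,0)$ have an isolated critical point with Milnor number $\mu$. Then $\OB(f)$ is obtained from the trivial open book by $\mu$ positive Hopf plumbings. Thus $h_f$ is a product of $\mu$ Dehn twists along spheres $S_i$, and there are disjoint Lagrangian discs $L_1^*,\dots,L_\mu^*\subset F_f$ such that $S_i$ meets $L_i^*$ transversely in one point and misses $L_j^*$ for $j\ne i$.
\end{Corollary}

The discs $L_i^*$ are the cocores of the handles. Forgetting the symplectic structure for $n=2$, we see that every algebraic link in $S^5$, with its Milnor fibration, is an iterated Hopf plumbing.

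\subsection{Complete intersections}
\begin{Corollary}\label{icis}
Up to deformation, the Milnor fiber of an isolated complete intersection singularity of dimension $n\ge1$ is the standard ball with $\mu$ Weinstein $n$-handles. For $n=2$, the contact link is therefore obtained by Legendrian surgery on a link with $\mu$ components in the standard $S^3$.
\end{Corollary}
\begin{proof}
Choose equations $f_1,\dots,f_k$ in $\C^{n+k}$ so that $X=\{f_1=\dots=f_{k-1}=0\}$ also has an isolated singularity. The Milnor fiber is $F_{f_k}$. Its deformation type does not depend on the regular value of $(f_1,\dots,f_k)$, as the complement of the discriminant is connected (\cite{Looijenga}). By Theorem \ref{main2}, it is obtained by attaching $n$-handles to $F_\ell$. Now $F_\ell$ is the Milnor fiber of the complete intersection $X\cap\ell\inv(0)\subset\C^{n+k-1}$, and we use induction on $k$. The number of handles is the middle Betti number $\mu$.
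\end{proof}

\begin{Remark}{\rm
For $n\ge3$, the handle count in Corollary \ref{icis} also follows from the work of Lazarev \cite{Lazarev}. For $n=2$ and $k=1$, its smooth version is the theorem of L\^e and Perron \cite{LP}.}
\end{Remark}

\subsection{Common stabilizations}
By Theorem \ref{main2}, all Milnor open books on $X$ have a common destabilization. In the other direction we have:

\begin{Theorem}\label{common}
Let $f_1,\dots,f_m:(X,0)\to(\C,0)$ be functions without critical points on $X\setminus\{0\}$. Then there is a function $p$ with the same property such that $\OB(p)$ is obtained from every $\OB(f_i)$ by positive Hopf plumbings.
\end{Theorem}
\begin{proof}
Let $p$ be a linear combination of the monomials of degree $k$ and $k+1$. Fix $f=f_i$. By Theorem \ref{main1}, it suffices to show that $(f,p)$ is an ordered pair for every large $k$ and almost every choice of the coefficients.

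Take a resolution $\widetilde X\to X$ which is an isomorphism outside of the origin, on which the maximal ideal defines a divisor $Z$, and on which $\operatorname{div}f=Z_f+\widetilde V$ has normal crossings. Here $\widetilde V$ is the strict transform of $f=0$. Take $k$ with $kZ\ge Z_f$. By Bertini's theorem, $\operatorname{div}p=kZ+\widetilde W$, where $\widetilde W$ is smooth and has normal crossings with $\operatorname{div}f$. In particular, $p$ has no critical points on $X\setminus\{0\}$, nor on $f\inv(0)\setminus\{0\}$. This gives (A1).

Consider a point of $\widetilde V\cap Z$. The logarithmic forms $df/f$ and $dp/p$ are independent there: their residues along $\widetilde V$ are $1$ and $0$, while $dp/p$ has a non-zero residue along a component of $Z$. The critical curve of $(f,p)$ has no branch in $fp=0$, so its strict transform misses $\widetilde V$. Outside of $\widetilde V$ the function $p/f$ is holomorphic, and (A3) follows.

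Finally, the monomials of degree $k$ and $k+1$ embed $X\setminus\{0\}$ in an affine space, and $p$ is a linear form on it. Thus (A2) follows from Lemma \ref{Sard}, as in the proof of Lemma \ref{generic}.
\end{proof}

\subsection{Appendix}
We illustrate the construction by two examples.

Example 1. Let $f=x_1^2+\dots+x_n^2+y^{k+1}$ and $g=y$. Then $\De=\{w=z^{k+1}\}$, and $\vphi=(k+1)\theta$ on $\La$. The annulus $C$ meets $\La$ at the $k$ points where $k\theta\equiv0$ modulo $2\pi$. The page $F_g$ is a ball, and its Lefschetz fibration has one critical point. The discs $L_1,\dots,L_k$ are thimbles of this critical point which end in $k$ different fibers.

Example 2. Let $X$ be the cone over a smooth projective variety $Y$ of dimension $n$, and let $f$ be a form of degree $d$ which cuts out a smooth divisor $Y_f\subset Y$. Let $Y_\ell$ be a generic hyperplane section. Then $F_\ell\cong Y\setminus Y_\ell$, and $F_f$ is a $d$-fold covering of $Y\setminus Y_f$. The number of plumbings is
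\[
(-1)^n\bigl(d\,\chi(Y\setminus Y_f)-\chi(Y\setminus Y_\ell)\bigr).
\]

\vspace{.3cm}
{\em Related problems.}
1. For which singular germs $(X,0)$ can the open book $\OB(\ell)$ itself be destabilized?

2. Our proof does not show that the intermediate open books in Theorem \ref{main2} come from functions on $X$. Can the plumbings be chosen so that they do?

\begin{thebibliography}{99}
\bibitem{BHH} J. Breen, K. Honda and Y. Huang, The Giroux correspondence in arbitrary dimensions, arXiv:2307.02317.
\bibitem{CNP} C. Caubel, A. N\'emethi and P. Popescu-Pampu, Milnor open books and Milnor fillable contact 3-manifolds, {\em Topology} 45 (2006).
\bibitem{Durfee} A. Durfee, Fibered knots and algebraic singularities, {\em Topology} 13 (1974).
\bibitem{Gabrielov} A. M. Gabrielov, Polar curves and intersection matrices of singularities, {\em Invent. Math.} 54 (1979).
\bibitem{Giroux} E. Giroux, G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures, {\em Proceedings of the ICM (Beijing, 2002)}, Vol. II.
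\bibitem{GP} E. Giroux and J. Pardon, Existence of Lefschetz fibrations on Stein and Weinstein domains, {\em Geom. Topol.} 21 (2017).
\bibitem{Ishikawa} M. Ishikawa, Plumbing constructions of connected divides and the Milnor fibers of plane curve singularities, {\em Indag. Math.} 13 (2002).
\bibitem{vanKoert} O. van Koert, Lecture notes on stabilization of contact open books, {\em M\"unster J. Math.} 10 (2017).
\bibitem{Lazarev} O. Lazarev, Simplifying Weinstein Morse functions, {\em Geom. Topol.} 24 (2020).
\bibitem{LP} L\^e D. T. and B. Perron, Sur la fibre de Milnor d'une singularit\'e isol\'ee en dimension complexe trois, {\em C. R. Acad. Sci. Paris} 289 (1979).
\bibitem{Looijenga} E. Looijenga, {\em Isolated singular points on complete intersections}, London Math. Soc. Lecture Note Ser. 77, 1984.
\bibitem{Milnor} J. Milnor, {\em Singular points of complex hypersurfaces}, Ann. of Math. Studies 61, 1968.
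\bibitem{MM} J. M. Montesinos-Amilibia and H. R. Morton, Fibred links from closed braids, {\em Proc. London Math. Soc.} 62 (1991).
\bibitem{OP} B. Ozbagci and P. Popescu-Pampu, Generalized plumbings and Murasugi sums, {\em Arnold Math. J.} 2 (2016), arXiv:1412.2229.
\bibitem{Saeki} O. Saeki, Theory of fibered 3-knots in $S^5$ and its applications, {\em J. Math. Sci. Univ. Tokyo} 6 (1999), 691--756.
\bibitem{Seidel} P. Seidel, {\em Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.
\bibitem{Siersma} D. Siersma, A bouquet theorem for the Milnor fibre, {\em J. Algebraic Geom.} 4 (1995).
\bibitem{Stallings} J. Stallings, Constructions of fibred knots and links, {\em Proc. Sympos. Pure Math.} 32, Part 2 (1978).
\bibitem{Tibar} M. Tib\u ar, Bouquet decomposition of the Milnor fibre, {\em Topology} 35 (1996).
\bibitem{Yildirim} Y. Yildirim, Classification of Legendrian doubles and suspensions, arXiv:2609.08557.
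\end{thebibliography}

\end{document}
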